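\documentclass[a4paper,10pt]{amsart}
\usepackage[margin=33mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\HH}{\mathbb H}
\newcommand{\TT}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\OO}{\mathcal O}
\newcommand{\BB}{\mathcal B}
\newcommand{\kk}{\mathbf k}
\newcommand{\Nm}{\mathrm N}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\SL}{\mathrm{SL}_2}
\newcommand{\eps}{\varepsilon}
\newcommand{\lp}{\preccurlyeq}

\title{The hyperbolic circle problem over CM points of Shimura curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every congruence arithmetic Fuchsian group, defined over an arbitrary totally real field, we lower Selberg's exponent $2/3$ in the hyperbolic circle problem by an absolute constant whenever the two points have complex multiplication by the same field. The proof combines Jutila's circle method, the $q$-analogue of van der Corput's method, and an operator norm estimate for small blocks of Kloosterman fractions.
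\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Let $\Gamma\subset\SL(\R)$ be a cofinite Fuchsian group and let $z,w$ be points of the hyperbolic plane $\HH$. The hyperbolic circle problem concerns the function
\[
N(X;z,w)=\#\{\gamma\in\Gamma:2\cosh d_\HH(z,\gamma w)\le X\}.
\]
Let $\phi_j$ be orthonormal eigenfunctions for the discrete spectrum of the Laplacian on $\Gamma\backslash\HH$, with eigenvalues $s_j(1-s_j)$, and put
\[
\mathcal M(X;z,w)=|\Gamma\cap\{\pm1\}|\sqrt\pi\sum_{1/2<s_j\le1}\frac{\Gamma(s_j-\frac12)}{\Gamma(s_j+1)}\phi_j(z)\overline{\phi_j(w)}X^{s_j}.
\]
Selberg \cite{Se} (see \cite[Theorem 12.1]{Iw}) showed that
\begin{equation}\label{selberg}
N(X;z,w)=\mathcal M(X;z,w)+O(X^{2/3}),
\end{equation}
and the true exponent is expected to be $1/2+\eps$, see \cite{Ch,PhR}.

Smaller exponents are known after averaging over the centre. Petridis and Risager \cite{PR} averaged over Heegner points of large discriminant, Alsina and Chatzakos \cite{AC} did the same on Shimura curves over $\Q$, and Bir\'o \cite{Bi} obtained the exponent $9/14$ in local square mean for the modular group. Chatzakos and Dimakis \cite{CD} recently reached $1/2+\eps$ for cocompact groups and almost all pairs $(z,w)$; see also \cite{Vo}. Their argument says nothing about a prescribed pair or about the diagonal. For prescribed points, Chatzakos, Cherubini, Lester and Risager \cite{CCLR} saved a factor $(\log X)^{1/6}$ in \eqref{selberg} when $\Gamma=\SL(\mathbb Z)$ and $z,w$ are Heegner points of different squarefree discriminants.

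\subsection{Main results and strategy of proof}
Let $F$ be a totally real field of degree $n$ with ring of integers $\OO$. Let $B$ be a quaternion algebra over $F$ that is split at the first real place and ramified at the other real places, so that $B\subset M_2(\R)$. We call a Fuchsian group $\Gamma\subset\SL(\R)\cap\R^\times B^\times$ a \emph{congruence group} if it contains with finite index a group
\[
\Gamma(N)=\{\gamma\in1+N\mathfrak O:\nr(\gamma)=1\},
\]
where $\mathfrak O$ is an order of $B$ and $N\ge1$ is an integer. A point $z\in\HH$ is a \emph{CM point} if it is fixed by a non-central element $x\in B^\times$. Its \emph{CM field} is $F(x)$.

\begin{theorem}\label{main}
There is an absolute constant $\delta>0$ with the following property. Let $\Gamma$ be a congruence group over a totally real field $F$, and let $z,w$ be CM points whose CM fields are isomorphic over $F$. Then
\[
N(X;z,w)=\mathcal M(X;z,w)+O_{\Gamma,z,w}(X^{2/3-\delta}).
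\]
\end{theorem}

The case $z=w$ is allowed, and the admissible pairs are dense in $\HH\times\HH$.

The theorem rests on an estimate for shifted convolution sums in intervals of the critical length $X^{2/3}$. For $x\in F\otimes\R=\R^n$ we write $x=(x_1,x')$ with $x'=(x_2,\dots,x_n)$, and $|x'|=|x_2|+\dots+|x_n|$. By a \emph{representation function} we mean
\begin{equation}\label{rep}
\lambda(m)=\#\{u\in\Lambda:\kappa u\bar u=m\},
\end{equation}
where $\Lambda$ is a coset of a lattice in a totally imaginary quadratic extension of $F$, and $\kappa\in F$ satisfies $\kappa_1>0$ and $\kappa u\bar u\in\OO$ for all $u\in\Lambda$. Let $1\le Z\le X^{1/100}$. A \emph{$Z$-weight} is a smooth real function $W$ supported in $[-Z,Z]$ with $W^{(j)}\ll_jZ^j$ for all $j\ge0$. We put
\[
\lambda_W(m)=\lambda(m)\,e^{-2\pi|m'|}\,W\Big(\frac{m_1-X}{X^{2/3}}\Big).
\]

\begin{theorem}\label{shifted}
There are absolute constants $A,\eta>0$ with the following property. Fix representation functions $\lambda,\tilde\lambda$ and $0\ne h\in\OO$. Then for all $Z$-weights $W,\tilde W$,
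\[
\sum_{m\in\OO}\lambda_W(m+h)\tilde\lambda_{\tilde W}(m)\ll X^{2/3+\eps}\int_\R\big|\widehat W(\xi)\widehat{\tilde W}(\xi)\big|\,d\xi+Z^AX^{2/3-\eta}.
\]
\end{theorem}

The first term accounts for the major arcs, and it will be small for the weights that we need. We add two remarks on the scope of these results.
\begin{enumerate}
\item Theorem \ref{main} falls short of a power saving for arbitrary points, which remains open. It also does not contain the theorem of \cite{CCLR}, where the two CM fields differ. We need a common CM field in order to write the norm form of $B$ as a difference of two binary forms over $F$, one of which measures the distance.
\item The constant $\delta$ is effective and does not depend on $F$. It is very small, and we have not tried to optimize it.
\end{enumerate}

We now outline the proof of Theorem \ref{shifted}, suppressing the other real places. Put $T=X^{1/3}$. The circle method and Voronoi summation lead to sums of the shape
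\begin{equation}\label{model}
\sum_{c,d\asymp T}e\Big(-\frac{h\bar d}c\Big)A(c,d)\overline{\tilde A(c,d)},\qquad A(c,d)=\sum_{m\asymp T}a_m\,e\Big(\frac{2\sqrt{mX}-md}c\Big),
\end{equation}
with bounded coefficients. Cauchy--Schwarz gives the bound $T^3$, which corresponds exactly to \eqref{selberg}. Nothing can be gained for a single modulus $c$, because $A(c,\cdot)$ is an essentially arbitrary function of $d$.

The gain comes from using neighbouring moduli together. On an $L\times L$ block of pairs $(c,d)$, with $L$ a small power of $T$, the function $A$ is a combination of only about $L$ plane waves. The block therefore contributes a bilinear form with an $L\times L$ matrix, and this matrix does not involve the coefficients. Its operator norm is controlled by four-point correlations of the fractions $e(h\bar d/c)$. These are sums of length $T$ to a modulus of size $T^4$, and they cancel if the moduli factor suitably.

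Jutila's circle method \cite{J2} lets us impose such a factorization, an idea used by Munshi \cite{Mu}. The correlations are estimated by the $q$-analogue of van der Corput's method, due to Heath-Brown \cite{HB} and iterated by Graham and Ringrose \cite{GR}. Irving \cite{Ir} used that method to pass a different barrier at $2/3$, for the divisor function in progressions. The transformation leading to \eqref{model} follows Jutila \cite{J1}, and the fourth moment of $A$ is a simple spacing problem of the kind introduced in \cite{BI}. For spectral treatments of shifted convolution sums over totally real fields see \cite{BH,CM}.

\subsection{An application to tessellations}
Tile $\HH$ by regular heptagons, three at each vertex. The centres of the tiles form the orbit of an elliptic point of order $7$ under the $(2,3,7)$ triangle group. This group has covolume $\pi/21$ and is the norm one group of a maximal order over $\Q(\cos\frac{2\pi}7)$, see \cite{Ta}. It has no eigenvalue in $(0,1/4)$, since Klein's quartic, which covers its quotient, has none \cite{FP}. Elliptic points are CM points, so Theorem \ref{main} gives the following.

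\begin{corollary}
The number of tiles whose centre lies within distance $R$ of the centre of a given tile is $3e^R+O(e^{(2/3-\delta)R})$.
\end{corollary}

\subsection{Structure of the paper}
Section \ref{S2} collects what we need about CM points, theta series and mean values. Section \ref{S3} treats the sums \eqref{model}. Theorem \ref{shifted} is proved in Section \ref{S4} and Theorem \ref{main} in Section \ref{S5}.

\section{Preliminaries}\label{S2}

\subsection{Notation}
Throughout, $X$ is large and
\[
T=X^{1/3},\qquad H=T^2.
\]
Implied constants may depend on $\eps$ and on all fixed data, but an $O(1)$ in an exponent is always absolute. We write $f\lp g$ for $f\ll Z^{O(1)}T^\eps g$. The symbol $\EE$ denotes an average over a finite set.

Let $\mathfrak d$ be the different of $F$, let $\Nm$ be the absolute norm, and let $\psi(x)=e(x_1+\dots+x_n)$. We normalize Lebesgue measure so that $\TT=\R^n/\OO$ has volume one. Put
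\[
\BB(Y)=\{x\in\R^n:|x_1|\le Y,\ |x_\nu|\le1\text{ for }\nu\ge2\}.
\]
A non-zero element $x$ of a fractional ideal $\mathfrak a$ has $|x_1\cdots x_n|\ge\Nm\mathfrak a$. Hence, for $R\geq 1$,
\begin{equation}\label{sep}
|x_1-y_1|\gg R^{1-n}\,\Nm\mathfrak a\qquad\text{if }x,y\in\mathfrak a,\quad x\ne y,\quad|x'|,|y'|\le R.
\end{equation}
By \eqref{sep} and the pigeonhole principle, $\#(\OO\cap\BB(Y))\asymp Y$ for $Y\ge1$. By Dirichlet's unit theorem, any given vector of $n-1$ positive numbers is comparable to $(|u_2|,\dots,|u_n|)$ for some unit $u$.

\subsection{CM points}
\begin{lemma}\label{param}
Let $\Gamma,z,w$ be as in Theorem \ref{main}. There are finitely many triples $(\lambda,\tilde\lambda,h)$, consisting of two representation functions and a totally positive $h\in\OO$, such that for every compactly supported function $f$,
\[
\sum_{\gamma\in\Gamma}f\big(2\cosh d_\HH(z,\gamma w)\big)=\sum_{(\lambda,\tilde\lambda,h)}\ \sum_{m\in\OO}\lambda(m+h)\tilde\lambda(m)f\Big(2+\frac{4m_1}{h_1}\Big).
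\]
Every non-zero term on the right satisfies $|m'+h'|+|m'|=|h'|$.
\end{lemma}

\begin{proof}
The points $\gamma w$ all have CM fields isomorphic to that of $w$. After splitting $\Gamma$ into cosets we may therefore assume $\Gamma=\Gamma(N)$.

The CM field $K\subset B$ of $z$ is totally imaginary. Write $B=K\oplus Kj$ with $ju=\bar uj$ and $j^2=b\in F$. Then
\[
\nr(u+vj)=u\bar u-bv\bar v,\qquad b_1>0,\qquad b_\nu<0\quad(\nu\ge2).
\]
By the Skolem--Noether theorem some $g\in B^\times$ maps $\{z,\bar z\}$ to $\{w,\bar w\}$. Since $j$ interchanges $z$ and $\bar z$, we may assume $gz=w$. Then $h=\nr(g)$ is totally positive.

In the disc model centred at $z$, the element $x=u+vj$ acts through a matrix $\left(\begin{smallmatrix}u&\varsigma v\\ \overline{\varsigma v}&\bar u\end{smallmatrix}\right)$ with $|\varsigma|^2=b_1$. If $\nr(x)=h$, this gives
\[
2\cosh d_\HH(z,xz)=2+4(bv\bar v)_1/h_1.
\]
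Now $\Gamma(N)g$ is the set of elements of reduced norm $h$ in the lattice coset $(1+N\mathfrak O)g$. This coset is a finite disjoint union of sets $\Lambda+\tilde\Lambda j$, with $\Lambda,\tilde\Lambda$ lattice cosets in $K$. Multiplying $g$ by a positive integer makes $u\bar u$ and $bv\bar v$ integral on them. The identity follows with $m=bv\bar v$. The last assertion holds because $m_\nu\le0\le m_\nu+h_\nu$ for $\nu\ge2$.
\end{proof}

\subsection{Theta series}
Let $\lambda$ be as in \eqref{rep}, let $\epsilon_\nu$ be the sign of $\kappa_\nu$, and put
\[
\theta(\tau)=\sum_m\lambda(m)e(m\cdot\tau)\qquad(\epsilon_\nu\Im\tau_\nu>0).
\]
We use the classical transformation theory of theta series \cite{Ei,We2} in the following form. (The substitution $\tau\mapsto\kappa\tau$ reduces it to the case $\kappa=1$.) The function $\theta$ is a Hilbert modular form of parallel weight one for a principal congruence subgroup $\Gamma_F(q)\subset\SL(\OO)$, where $q$ is a positive integer. For every $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\SL(F)$ we have
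\begin{equation}\label{theta}
\theta(\gamma\tau)=\prod_{\nu=1}^n(c_\nu\tau_\nu+d_\nu)\sum_m\lambda_\gamma(m)e(m\cdot\tau),
\end{equation}
and the last series is a finite linear combination of theta series of the form $\kappa u\bar u$ on lattice cosets. We use the same $q$ for $\lambda$ and $\tilde\lambda$.

Fix integral ideals representing the ideal classes of $F$, and a positive integer $D$ lying in all of them. Let
\[
\mathcal G=\SL(F)\cap M_2(D^{-1}\OO).
\]
Two elements of $\mathcal G$ that are congruent modulo $qD$ lie in the same coset $\Gamma_F(q)\gamma$. Thus only finitely many functions $\lambda_\gamma$ arise from $\gamma\in\mathcal G$. They are supported on a fixed fractional ideal $\mathfrak m$ and satisfy the divisor bound $\lambda_\gamma(m)\ll(1+|\Nm m|)^\eps$.

\subsection{Voronoi summation}
We want to transform the generating function
\[
S(\alpha)=\sum_m\lambda_W(m)\psi(m\alpha).
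\]
For $1\le U\le T$, a \emph{dual sum of size $U$} is a function
\begin{equation}\label{dual}
A(c,d)=\sum_ma_m\,e\Big(\frac{Y\sqrt{m_1}-m_1d_1}{c_1}\Big),\qquad|a_m|\le\Big(\frac T{m_1}\Big)^{1/4},
\end{equation}
where $Y$ is real with $|Y|\asymp T^{3/2}$, and $m\in\mathfrak m$ satisfies $0<m_1\le TU^2$ and $|m'|\le(\log T)^2$. By \eqref{sep}, the numbers $m_1$ are $\gg T^{-\eps}$ and are spaced $\gg T^{-\eps}$ apart.

Let $\alpha\in\R^n$ and $\gamma\in\mathcal G$ with $c\ne0$. Put
\begin{equation}\label{tau}
\beta=\alpha-\frac ac,\qquad\tau_\nu=\gamma_\nu^{-1}(\alpha_\nu+i\epsilon_\nu)=-\frac{d_\nu}{c_\nu}-\frac1{c_\nu^2(\beta_\nu+i\epsilon_\nu)}\quad(\nu\ge2).
\end{equation}
We say that $\gamma$ is \emph{adapted} to $\alpha$ if $1\ll c_1\le T^{11/10}$, if $\beta_1\ll1/T$, and if each $\tau_\nu$ lies in a fixed compact subset of its half-plane. This notion does not depend on the signs $\epsilon_\nu$.

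\begin{lemma}\label{voronoi}
Let $\gamma$ be adapted to $\alpha$, with $c_1\asymp C$. Let $J\subset(0,TU^2]$ be an interval containing every $y>0$ with
\begin{equation}\label{window}
\big|\sqrt{yT}-Hc_1|\beta_1|\big|\le CZT^\eps.
\end{equation}
Then $S(\alpha)=S^0+S^1+O(T^{-10})$, where
\[
S^0\ll\frac HC\,|\widehat W(-H\beta_1)|,\qquad S^1=\frac T{\sqrt C}\int\omega(\vartheta)A_\vartheta(c,d)\,d\mu(\vartheta).
\]
Here $\mu$ is a positive measure of mass $\lp1$, and each $A_\vartheta$ is a dual sum of size $U$ supported on $m_1\in J$. The measure and the functions $A_\vartheta$ depend on $\alpha$ and $\gamma$ only through $C$, $J$ and the coset $\Gamma_F(q)\gamma$. Moreover
\[
\omega(\vartheta)=\omega_0(\vartheta,c,\beta)\prod_{\nu\ge2}(\sigma_\nu-\tau_\nu)^{-1},\qquad|\omega_0|\le1,
\]
where $\sigma_\nu=\sigma_\nu(\vartheta)$ lies on a fixed circle surrounding the compact set that contains $\tau_\nu$.
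\end{lemma}

\begin{proof}
If $\gamma\tau=a/c+\zeta$, then $c\tau+d=-1/(c\zeta)$ and $\tau=-d/c-1/(c^2\zeta)$. At the first place we have
\[
\frac{-1}{c_1\zeta_1}\,e\Big(\frac{-m_1}{c_1^2\zeta_1}\Big)=\frac{2\pi i}{c_1}\int_0^\infty e(x\zeta_1)J_0\Big(\frac{4\pi\sqrt{m_1x}}{c_1}\Big)dx.
\]
By Fourier inversion, $W((x-X)/H)e(\beta_1x)$ is a superposition, with Schwartz density, of the functions $e(x\zeta_1)$ with $\Im\zeta_1=1$. Hence \eqref{theta} gives
\[
S(\alpha)=\frac{2\pi i}{c_1}\prod_{\nu\ge2}(c_\nu\tau_\nu+d_\nu)\sum_m\lambda_\gamma(m)\,e\Big(-\frac{m_1d_1}{c_1}\Big)e(m'\cdot\tau')\,\mathcal I(m_1),
\]
where
\[
\mathcal I(y)=\int W\Big(\frac{x-X}H\Big)e(\beta_1x)J_0\Big(\frac{4\pi\sqrt{yx}}{c_1}\Big)dx.
\]
The factors $c_\nu\tau_\nu+d_\nu$ depend only on $c$ and $\beta$, and have modulus $|\Im\tau_\nu|^{1/2}\asymp1$. We let $S^0$ be the term $m=0$.

For $y\ge T^{-1/10}$ the argument of $J_0$ exceeds $T^{1/3}$. Write $J_0(4\pi t)=\sum_\pm e(\pm2t)j_\pm(t)$ with $t^lj_\pm^{(l)}(t)\ll_lt^{-1/2}$, and substitute $x=X+Hs$. The derivative of the phase with respect to $s$ is
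\[
H\beta_1\pm\frac{\sqrt{yT}}{c_1}\big(1+O(Z/T)\big),
\]
and the higher derivatives are $\ll\sqrt{yT}/(c_1T)$. Let $\Delta=\big|\sqrt{yT}/c_1-H|\beta_1|\big|$ and recall that $H\beta_1\ll T$. If \eqref{window} fails, then $\Delta\gg ZT^\eps$, the first derivative is $\gg\Delta$, and the others are $\ll\Delta$. Repeated integration by parts then gives $\mathcal I(y)\ll_lHZ(Z/\Delta)^l$ for all $l$. Also $e(m'\cdot\tau')$ decays exponentially in $|m'|$. With an error $O(T^{-10})$ we may therefore restrict the terms $m\ne0$ to $|m'|\le(\log T)^2$, which forces $m_1\ge T^{-1/10}$, and then to $m_1\in J$.

In the remaining terms we replace $j_\pm(t)$ by a sufficiently long initial segment of its asymptotic expansion in the powers $t^{-1/2-l}$. We express $e(m'\cdot\tau')$ by Cauchy's formula as an integral of $e(m'\cdot\sigma)$ over the product of the circles. We then take $\vartheta=(x,\sigma,\pm,l)$ and $Y=\pm2\sqrt x$. Since $C\le\sqrt{m_1x}$ and
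\[
\frac HC\Big(\frac C{\sqrt{m_1X}}\Big)^{1/2}=\frac T{\sqrt C}\Big(\frac T{m_1}\Big)^{1/4},
\]
the sum has the stated form, with $\mu$ of mass $\ll ZT^\eps$.
\end{proof}

\subsection{Mean values}
We use the large sieve in the following form. Let $x_r$ be points spaced at least $\Delta$ apart in an interval of length $R\ge\Delta$, and let $\xi_m$ be finitely many real numbers in an interval of length $\Xi$. Then
\begin{equation}\label{LS}
\sum_r\Big|\sum_mb_me(\xi_mx_r)\Big|^2\ll(\Delta^{-1}+\Xi)R\sum_{|\xi_m-\xi_l|\le1/R}|b_mb_l|.
\end{equation}
To see this, translate the frequencies into $[0,\Xi]$ and apply the Sobolev--Gallagher inequality. Then majorize the interval of integration by a Fej\'er kernel whose Fourier transform is supported in $[-1/R,1/R]$.

\begin{lemma}\label{fourth}
Let $A$ be a dual sum of size $U$. Then
\[
\sum_{c,d}|A(c,d)|^4\ll U^{O(1)}T^{4+\eps},
\]
where $c,d\in D^{-1}\OO$ satisfy $T/U\ll c_1\ll TU$, $d_1\ll TU$ and $|c'|,|d'|\ll1$.
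\end{lemma}

\begin{proof}
We suppress factors $U^{O(1)}T^\eps$. It is enough to treat a dyadic range $m_1\asymp R$ with $T^{-\eps}\ll R\le TU^2$. Write
\[
A(c,d)^2=\sum_sA_s(c)e\Big(-\frac{s_1d_1}{c_1}\Big),\qquad A_s(c)=\sum_ma_ma_{s-m}\,e\Big(\frac{Yg_s(m_1)}{c_1}\Big),
\]
where $g_s(x)=\sqrt x+\sqrt{s_1-x}$. By \eqref{sep} and \eqref{LS},
\[
\sum_d|A(c,d)|^4\ll T\sum_s|A_s(c)|^2.
\]
The points $Y/c_1$ are spaced $\gg T^{-1/2}U^{-2}$ apart in an interval of length $\ll T^{1/2}U$, and $g_s\ll T^{1/2}U$. A second application of \eqref{LS} gives
\[
\sum_c|A_s(c)|^2\ll T\cdot\frac TR\cdot\#\{(m,l):|g_s(m_1)-g_s(l_1)|\le T^{-1/2}\}.
\]
Since $(g_s(x)^2-s_1)^2=4x(s_1-x)$, each pair counted satisfies
\[
|m_1-l_1|\,|m_1+l_1-s_1|\ll R^{3/2}T^{-1/2}\le RU.
\]
The elements $m-l$ and $m+l-s$ determine the pair, and their first coordinates are $O(R)$. By \eqref{sep} there are $\ll R$ pairs for each $s$, and $\ll R$ values of $s$. The total is $\ll T^3R$.
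\end{proof}

\section{Bilinear forms with Kloosterman fractions}\label{S3}

Let $1\le M\le T^{1/20}$, and put $Q=TM$ and $P=Q^{1/2}$. By the prime ideal theorem there are $\gg P/\log P$ principal prime ideals of degree one with norm in $[P,2P]$. Each has a generator $p$ with $p_1\asymp P$, $p_1>0$, and $|p_\nu|\asymp1$ for $\nu\ge2$. Choose one such generator for each ideal, and let $\mathcal P$ consist of those in the most popular class modulo $q$. As $T$ is large, no $p\in\mathcal P$ divides $qh\mathfrak d$. Our set of moduli is
\[
\mathcal C=\{pp^*:p,p^*\in\mathcal P,\ p\ne p^*\}.
\]
We put $K(c,d)=\psi(-h\bar d/c)$ if $c\in\mathcal C$ and $d$ has an inverse $\bar d$ modulo $c$, and $K(c,d)=0$ otherwise.

A function $w$ on $\R^n$ is called \emph{regular} if $w(Qx_1,x')$ is supported in a fixed compact set and has derivatives $O_j(1)$ of each order $j\ge0$. This section proves the following estimate, in which $T^3$ would be the trivial bound.

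\begin{theorem}\label{bilinear}
Let $A,\tilde A$ be dual sums of size $U\ge M$, and let $w_c$ be regular for each $c\in\mathcal C$. Then
\[
\sum_{c\in\mathcal C}\sum_{d\in q\OO}w_c(d)K(c,d)A(c,d)\overline{\tilde A(c,d)}\ll U^{O(1)}T^{3-1/10240+\eps}.
\]
\end{theorem}

\subsection{Four-point correlations}
Let $L=T^{1/2560}$ and $\mathcal K=q(\OO\cap\BB(L))$, so that $\#\mathcal K\asymp L$. Elements of $\mathcal K^2$ are written $\kk=(k,l)$.

\begin{lemma}\label{corr}
Let $\kk^{(1)},\dots,\kk^{(4)}\in\mathcal K^2$, and assume that $\{\kk^{(1)},\kk^{(3)}\}\ne\{\kk^{(2)},\kk^{(4)}\}$ as multisets. Let $c\in\OO$ and $\xi\in\R$, and let $w$ be regular. Writing $K_j(d)=K((c,d)+\kk^{(j)})$, we have
\[
\sum_{d\in q\OO}w(d)e(\xi d_1)K_1(d)\overline{K_2(d)}K_3(d)\overline{K_4(d)}\ll Q^{1-1/512}.
\]
\end{lemma}

\begin{proof}
We may assume that all four moduli $c+k^{(j)}$ lie in $\mathcal C$. By hypothesis there is a $k$ for which the integer-valued measure
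\[
\varpi=\sum_{j:\,k^{(j)}=k}(-1)^j\delta_{l^{(j)}}
\]
is non-zero. Let $p\in\mathcal P$ divide $c+k$. Non-zero differences of elements of $\mathcal K$ have norm $O(L)$, so they are not divisible by $p$. Hence $p\nmid c+k^{(j)}$ when $k^{(j)}\ne k$, and $\varpi$ remains non-zero on $\OO/p$.

By the Chinese remainder theorem, $K_1\overline{K_2}K_3\overline{K_4}=f_0f_1\cdots f_7$ with $|f_r|\le1$. For $r\ge1$ the function $f_r$ is periodic modulo some $\pi_r\in\mathcal P\setminus\{p\}$; if fewer primes occur, some $f_r$ are constant. The function $f_0$ is periodic modulo $p$, and outside at most four classes it is
\[
f_0(d)=\psi\Big(\frac gp\sum_l\varpi(l)\,\overline{d+l}\Big)\qquad\text{for some }g\text{ with }p\nmid g.
\]

Let $\mathcal S=q(\OO\cap\BB(P))$. The set $\pi_r\mathcal S$ lies in a fixed dilate of $\BB(Q)$. If $G$ is supported in such a dilate, then averaging over the shifts $d\mapsto d+\pi_rs$ and applying Cauchy--Schwarz gives
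\[
\Big|\frac1Q\sum_{d\in q\OO}f_r(d)G(d)\Big|^2\ll\EE_{s,s^*\in\mathcal S}\Big|\frac1Q\sum_{d\in q\OO}G(d+\pi_rs)\overline{G(d+\pi_rs^*)}\Big|.
\]
We apply this for $r=1,\dots,7$ in turn. The character $e(\xi d_1)$ disappears at the first step. If $\Sigma$ denotes the sum in the lemma, we obtain
\begin{equation}\label{vdc}
\Big|\frac\Sigma Q\Big|^{128}\ll\EE_{s_1,s_1^*,\dots,s_7,s_7^*\in\mathcal S}\Big|\frac1Q\sum_{d\in q\OO}w^*(d)f^*(d)\Big|.
\end{equation}
Here $w^*$ is regular, and $f^*$ is periodic modulo $p$ and bounded by $1$. Outside $O(1)$ classes, $f^*$ is given by the formula for $f_0$ with $\varpi$ replaced by the measure
\[
\varpi^*=\varpi*(\delta_{\pi_1s_1}-\delta_{\pi_1s_1^*})*\dots*(\delta_{\pi_7s_7}-\delta_{\pi_7s_7^*})
\]
on $\OO/p$.

By \eqref{sep}, the tuples with $p\mid s_r-s_r^*$ for some $r$ form a proportion $O(1/P)$, and we bound them trivially. Consider any other tuple. The group $\OO/p$ has prime order, so each of the seven differences has non-zero Fourier coefficient at every non-trivial character. The measure $\varpi$ is not constant, so it has a non-zero coefficient at some non-trivial character. Hence $\varpi^*\ne0$. Its values are integers of size at most $2^9$, so $\sum_l\varpi^*(l)/(d+l)$ is a non-constant rational function over $\OO/p$ with $O(1)$ simple poles. Weil's bound \cite{We1} gives
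\[
\sum_{d\bmod p}f^*(d)\ll P^{1/2}.
\]

Finally we apply Poisson summation modulo $qp$. A non-zero dual vector $y$ has $|Qy_1y_2\cdots y_n|\gg Q/P=P$, so by the rapid decay of $\widehat{w^*}$ these vectors contribute negligibly. The right side of \eqref{vdc} is therefore $O(P^{-1/2})=O(Q^{-1/4})$.
\end{proof}

\subsection{Proof of Theorem \ref{bilinear}}
We replace $v=(c,d)$ by $v+\kk$ and average over $\kk\in\mathcal K^2$. Afterwards $v$ runs over a set $\mathcal V\subset\OO\times q\OO$ on which $c_1\asymp Q$, $d_1\ll Q$ and $|c'|,|d'|\ll1$. There are $O(Q)$ values of $c$, and $\#\mathcal V\ll Q^2$.

Put $u=\sqrt{m_1/T}\in(0,U]$. Passing from $v$ to $v+\kk$ multiplies the $m$th term of \eqref{dual} by $e(\rho u+\varrho u^2)$, where
\[
\rho=Y\sqrt T\Big(\frac1{c_1+k_1}-\frac1{c_1}\Big),\qquad\varrho=\frac T{c_1+k_1}\Big(\frac{d_1k_1}{c_1}-l_1\Big).
\]
Both numbers are $O(L)$. The first does not depend on $d$, and the second is an affine function of $d_1$. For $\tilde A$ we get the same $\varrho$ and an analogous $\tilde\rho$.

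Let $u_j=j/(LU)$ for $0\le j\le LU^2$, and put $E_\kk(j)=e(\rho u_j+\varrho u_j^2)$. For $u_j\le u<u_j+1/(LU)$,
\[
e(\rho u+\varrho u^2)=E_\kk(j)\sum_{r,s\ge0}\frac{(4\pi i)^{r+s}}{r!\,s!}\Big(\frac\rho L\Big)^r\Big(\frac\varrho L\Big)^s\Big(\frac{L(u-u_j)}2\Big)^r\Big(\frac{L(u^2-u_j^2)}2\Big)^s.
\]
The last two factors are at most $1$, and we absorb them into $a_m$. We absorb $(\rho/L)^r(\varrho/L)^s$ into the weight, which stays regular after division by $C_0^{r+s}$ for a suitable constant $C_0$. The factorials make the series converge. We treat $\tilde A$ in the same way. It therefore suffices to bound
\[
\Sigma=\sum_{v\in\mathcal V}\sum_{j,j^*}A_j(v)\overline{\tilde A_{j^*}(v)}\,\mathbf M_v(j,j^*),
\]
where
\[
\mathbf M_v(j,j^*)=\EE_\kk\,w_{c,\kk}(d)K(v+\kk)E_\kk(j)\overline{\tilde E_\kk(j^*)}.
\]
Here $A_j$ and $\tilde A_j$ are the parts of two dual sums with $u$ in the $j$th interval, and each $w_{c,\kk}$ is regular.

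For any choice of signs, $\sum_j\pm A_j$ is a dual sum. Averaging Lemma \ref{fourth} over the signs gives
\[
\sum_{v\in\mathcal V}\Big(\sum_j|A_j(v)|^2\Big)^2\ll U^{O(1)}T^{4+\eps},
\]
and likewise for $\tilde A$. The fourth power of the operator norm of $\mathbf M_v$ is at most $\operatorname{tr}\big((\mathbf M_v\mathbf M_v^*)^2\big)$. H\"older's inequality now yields
\begin{equation}\label{holder}
\Sigma\ll U^{O(1)}T^{5/2+\eps}\Big(\sum_v\operatorname{tr}\big((\mathbf M_v\mathbf M_v^*)^2\big)\Big)^{1/4}.
\end{equation}
Write $G_r=w_{c,\kk^{(r)}}(d)K(v+\kk^{(r)})$ and $\mathcal J_{rs}=\sum_j\overline{E_{\kk^{(r)}}(j)}E_{\kk^{(s)}}(j)$, and define $\tilde{\mathcal J}_{rs}$ similarly. Then
\[
\operatorname{tr}\big((\mathbf M_v\mathbf M_v^*)^2\big)=\EE_{\kk^{(1)},\dots,\kk^{(4)}}\,G_1\overline{G_2}G_3\overline{G_4}\,\tilde{\mathcal J}_{12}\mathcal J_{23}\tilde{\mathcal J}_{34}\mathcal J_{41}.
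\]

Suppose first that $\{\kk^{(1)},\kk^{(3)}\}\ne\{\kk^{(2)},\kk^{(4)}\}$. The product of the four sums $\mathcal J$ has $O(L^4U^8)$ terms. As a function of $d$, each term is a constant of modulus one times a character $e(\xi d_1)$. By Lemma \ref{corr}, these quadruples contribute $\ll L^4U^8Q^{2-1/512}$ to the sum over $v$.

Next suppose that $\kk^{(1)}=\kk^{(2)}$ and $\kk^{(3)}=\kk^{(4)}$; the other pairing is symmetric. For each $v$ the contribution is
\[
\ll L^{-4}(LU^2)^2\,\EE_{\kk^{(2)},\kk^{(3)}}|\mathcal J_{23}|^2.
\]
Write $\kk^{(3)}=(k,l)$ and fix everything except $l$. Then $\mathcal J_{23}=\sum_jb_je(-\xi_jl_1)$ with $|b_j|=1$ and $\xi_j=Tu_j^2/(c_1+k_1)\ll U^2$. The condition $|\xi_j-\xi_{j^*}|\ll1/L$ implies $|j^2-j^{*2}|\ll LU^3$, which has $\ll LU^3\log T$ solutions. So \eqref{LS} gives $\EE_l|\mathcal J_{23}|^2\ll LU^5\log T$.

Altogether
\[
\sum_v\operatorname{tr}\big((\mathbf M_v\mathbf M_v^*)^2\big)\ll U^{O(1)}T^{2+\eps}\big(L^{-1}+L^4T^{-1/512}\big)\ll U^{O(1)}T^{2-1/2560+\eps}.
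\]
Inserting this in \eqref{holder} proves the theorem.\qed

\section{The shifted convolution sum}\label{S4}

Let $\tilde S$ be the generating function of $\tilde\lambda_{\tilde W}$. The sum in Theorem \ref{shifted} equals
\begin{equation}\label{circle}
\int_\TT S(\alpha)\overline{\tilde S(\alpha)}\psi(-h\alpha)\,d\alpha.
\end{equation}

\subsection{Jutila's approximation}
Fix a smooth $\varphi_0\ge0$ of integral one supported in $[-1,1]^n$, and let $\varphi(\beta)=H\varphi_0(H\beta_1,\beta')$. Put
\[
I(\alpha)=\frac1\Phi\sum_{c\in\mathcal C}\sum_{\substack{a\in\OO\\(a,c)=1}}\varphi\Big(\alpha-\frac ac\Big),\qquad\Phi=\sum_{c\in\mathcal C}\#(\OO/c)^\times\gg\frac{Q^2}{(\log Q)^2}.
\]

\begin{lemma}\label{jutila}
We have $I(\alpha)\ll T^\eps$ and $\int_\TT|1-I|^2\ll T^\eps M^{-2}$.
\end{lemma}

\begin{proof}
Distinct pairs $(a,c)$ give distinct fractions. If $a/c$ and $a^*/c^*$ both contribute to $I(\alpha)$, then $ac^*-a^*c$ is a non-zero element of $\OO$ that is bounded at the places $\nu\ge2$. By \eqref{sep}, the first coordinates of the two fractions differ by $\gg Q^{-2}$. So $O(Q^2/H)$ terms contribute, which proves the first bound.

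The mean of $I$ is $1$. At $0\ne y\in\mathfrak d^{-1}$ its Fourier coefficient is $\widehat\varphi(y)/\Phi$ times a sum of Ramanujan sums. This sum is bounded by
\[
\sum_{c\in\mathcal C}\Nm(c\OO+y\mathfrak d)\le\sum_{\mathfrak e\mid y\mathfrak d}\Nm\mathfrak e\cdot\#(\mathcal C\cap\mathfrak e)\ll Q|\Nm y|^\eps,
\]
again by \eqref{sep}. Since $\widehat\varphi$ decays rapidly outside $\BB(H)$, Parseval's identity gives $\int_\TT|1-I|^2\ll H^{1+\eps}Q^2/\Phi^2$.
\end{proof}

\subsection{The approximation error}
Since $M$ will be a very small power of $T$, we must show that $S\tilde S$ does not concentrate on the set where $I$ is far from $1$. For this we need rational approximations to every $\alpha$. Fix a bounded fundamental domain $\mathcal F$ for $\OO$ in $\R^n$.

\begin{lemma}\label{dirichlet}
For every $\alpha\in\mathcal F$ there is an adapted $\gamma\in\mathcal G$ with
\[
c_1\ll T,\qquad c_1\beta_1\ll1/T,\qquad d_1\ll c_1,\qquad|c'|,|d'|\ll1.
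\]
Each bottom row $(c,d)$ belongs to $O(1)$ of the matrices that arise.
\end{lemma}

\begin{proof}
For $(a,c)\in F^2$ put
\[
r_1=\max(|c_1|/T,\,T|c_1\alpha_1-a_1|),\qquad r_\nu=\max(|c_\nu|,|c_\nu\alpha_\nu-a_\nu|)\quad(\nu\ge2).
\]
Minkowski's theorem gives a non-zero $(a,c)\in\OO^2$ with every $r_\nu\ll1$. Here $c\ne0$, since otherwise $|\Nm a|\ll1/T$. Multiply $(a,c)$ by an element of $F^\times$ so that $a\OO+c\OO$ becomes one of our class representatives $\mathfrak a$. The multiplier has bounded norm, so $r_1\cdots r_n\ll1$ still holds. Multiplying further by a unit we achieve $c_1>0$ and $r_\nu\asymp1$ for $\nu\ge2$. Then $r_1\ll1$, and $c_1\gg1$ by \eqref{sep}.

Choose $b,d\in\mathfrak a^{-1}$ with $ad-bc=1$. Then $\gamma\in\mathcal G$ and $|\Im\tau_\nu|\asymp r_\nu^{-2}\asymp1$. Multiplying $\gamma$ on the right by $\left(\begin{smallmatrix}1&k\\0&1\end{smallmatrix}\right)$ with $k\in\OO$ subtracts $k$ from the vector $(-d_1/c_1,\Re\tau')$, so we may assume that this vector is bounded. For $\nu\ge2$ the matrix $\gamma_\nu$ now maps a point of one compact set into another compact set, so it is bounded. This proves the first assertion.

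Two of these matrices with the same bottom row differ on the left by $\left(\begin{smallmatrix}1&k\\0&1\end{smallmatrix}\right)$ with $k\in D^{-2}\OO$. Since $a_1/c_1$ and the $\gamma_\nu$ with $\nu\ge2$ are bounded, so is $k$.
\end{proof}

\begin{lemma}\label{error}
There is an absolute constant $\eta_1>0$ such that
\[
\int_\TT|S\tilde S|\,|1-I|\ll T^{2+\eps}\int_\R|\widehat W\widehat{\tilde W}|+Z^{O(1)}T^{2+\eps}M^{-\eta_1}.
\]
\end{lemma}

\begin{proof}
Attach to each $\alpha\in\mathcal F$, measurably, one matrix from Lemma \ref{dirichlet}. For dyadic $C$ with $1\ll C\ll T$, let $\mathcal F_C$ be the set on which $C\le c_1<2C$. By \eqref{sep} it involves $O(C)$ values of $c$ and $O(C^2)$ matrices. We treat the finitely many cosets $\Gamma_F(q)\gamma$ separately, and decompose $S$ and $\tilde S$ by Lemma \ref{voronoi}. Let $1\le V\le M$.

Suppose first that $C\le T/V$. Integrating over $\beta_1$ gives
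\[
\int_{\mathcal F_C}|S^0\tilde S^0|\ll H\int_\R|\widehat W\widehat{\tilde W}|,\qquad\int_{\mathcal F_C}|S^0|^2\ll HZ.
\]
To bound $S^1$ we subdivide according to $j=\lfloor Hc_1|\beta_1|/C\rfloor\ll T/C$. Given $\gamma$ and $j$, the corresponding $\alpha$ form a set of measure $O(1/H)$. On it we use the interval
\[
J_j=\{y>0:|\sqrt{yT}-jC|\le2CZT^\eps\}.
\]
These intervals have length $\lp C$ and consist of numbers $\lp T$. Each point lies in $\lp1$ of them. For fixed $c$ the points $d_1/c_1$ are bounded and spaced $\gg1/C$ apart. So \eqref{LS} gives, for any dual sum $A$ supported on $J_j$,
\[
\sum_{c,d}|A(c,d)|^2\lp C^2\sum_{m_1\in J_j}\Big(\frac T{m_1}\Big)^{1/2},
\]
with $m$ restricted as in \eqref{dual}. Summing over $j$ we find
\[
\int_{\mathcal F_C}|S^1|^2\lp\frac1H\cdot\frac{T^2}C\cdot C^2T=CT\le\frac{T^2}V.
\]
The same bounds hold for $\tilde S$. As $|1-I|\ll T^\eps$, Cauchy--Schwarz shows that the three products involving $S^1$ or $\tilde S^1$ contribute $\lp T^2V^{-1/2}$.

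Now suppose that $C>T/V$. We take $U=VZT^{2\eps}$ and $J=(0,TU^2]$. Then $S^0\ll TVZ$, and each $\gamma$ is attached to a set of measure $O(V/T^2)$. By Lemma \ref{fourth},
\[
\int_{\mathcal F_C}\big(|S|^4+|\tilde S|^4\big)\lp V^{O(1)}T^4.
\]
By H\"older's inequality and Lemma \ref{jutila}, this range contributes $\lp V^{O(1)}T^2/M$. The lemma follows on taking $V=M^{2\eta_1}$ with $\eta_1$ sufficiently small.
\end{proof}

\subsection{Proof of Theorem \ref{shifted}}
By Lemma \ref{error} we may insert $I(\alpha)$ into \eqref{circle}. The integral becomes
\[
\frac1\Phi\int_{\R^n}\varphi(\beta)\psi(-h\beta)\sum_{c\in\mathcal C}\ \sum_{a\in(\OO/c)^\times}\psi\Big(-\frac{ha}c\Big)S\Big(\frac ac+\beta\Big)\overline{\tilde S\Big(\frac ac+\beta\Big)}\,d\beta.
\]
Fix $\chi\in C_c^\infty(\R^n)$ with $\chi\ge0$ and $\sum_{k\in q\OO}\chi(x+k)=1$. The sum over $a$ can be written as a sum over all $d\in q\OO$ coprime to $c$, with weight $\chi(d/c)$ and $a\equiv\bar d\pmod c$. Choose $a\in q\OO$ and put $b=(ad-1)/c$. All $c\in\mathcal C$ are congruent modulo $q$, so the resulting matrices $\gamma\in\SL(\OO)$ lie in a single coset of $\Gamma_F(q)$. They are adapted to $a/c+\beta$ by \eqref{tau}.

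We apply Lemma \ref{voronoi} with $C=Q$, $U=MZT^{2\eps}$ and $J=(0,TU^2]$. Here $S^0,\tilde S^0\ll TZ/M$. Moreover $I\ll T^\eps$, and $\int_\TT(|S|^2+|\tilde S|^2)\lp T^2$ by Parseval. Replacing $S$ and $\tilde S$ by $S^1$ and $\tilde S^1$ therefore costs $\lp T^2/M$.

Now fix $\beta$ and the parameters $\vartheta,\tilde\vartheta$ of the two integrals. By \eqref{tau}, the function
\[
w_c(d)=\chi(d/c)\,\omega(\vartheta)\overline{\tilde\omega(\tilde\vartheta)}
\]
is regular. Theorem \ref{bilinear} bounds the remaining expression by
\[
\lp\frac1\Phi\cdot\frac{T^2}Q\cdot M^{O(1)}T^{3-1/10240}\lp M^{O(1)}T^{2-1/10240}.
\]
Hence \eqref{circle} is
\[
\ll T^{2+\eps}\int_\R|\widehat W\widehat{\tilde W}|+Z^{O(1)}T^{2+\eps}\big(M^{-\eta_1}+M^{-1}+M^{O(1)}T^{-1/10240}\big).
\]
We finish by taking $M$ to be a sufficiently small absolute power of $T$.\qed

\section{Proof of the main theorem}\label{S5}

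Fix an even smooth function $g\ge0$ of integral one supported in $[-1,1]$. We drop $z,w$ from the notation and put
\[
N_Y(X)=\int_\R N(X+Yy)g(y)\,dy.
\]
Spectral theory evaluates $N_Y$ for $Y$ slightly larger than $X^{2/3}$. Theorem \ref{shifted} then lets us pass to $Y$ slightly smaller than $X^{2/3}$.

\begin{lemma}\label{spectral}
For $X^{2/3}\le Y\le X^{3/4}$ we have $N_Y(X)=\mathcal M(X)+O(XY^{-1/2})$.
\end{lemma}

\begin{proof}
Let $h_R$ be the Selberg--Harish-Chandra transform of the indicator function of a disc of radius $R$, and let $x=2\cosh R$. We use the following standard estimates, see \cite[Lemma 2.4]{Ch} and \cite[Chapter 12]{Iw}. For $t\ge1$,
\[
h_R(t)=2\sqrt{2\pi\sinh R}\;t^{-3/2}\cos(tR-\tfrac{3\pi}4)+O(x^{1/2}t^{-5/2}).
\]
For $0\le t\le1$ we have $h_R(t)\ll x^{1/2}\log x$. For fixed $s=\frac12+it\in(\frac12,1]$ we have
\[
h_R(t)=\sqrt\pi\,\frac{\Gamma(s-\frac12)}{\Gamma(s+1)}\,x^s+O(x^{1/2}).
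\]

The kernel defining $N_Y(X)$ is smooth and compactly supported, so the pre-trace formula \cite[Theorem 7.4]{Iw} applies. Its transform is the average of $h_R$ over $x=X+Yy$ against $g(y)\,dy$. As $g$ is even, the eigenvalues below $1/4$ contribute $\mathcal M(X)+O(X^{1/2}+Y^2/X)$. For $t\ge1$, one integration by parts in $y$ bounds the transform by
\[
O\Big(X^{1/2}t^{-3/2}\min\Big(1,\frac X{tY}\Big)\Big).
\]
By the local Weyl law \cite[Proposition 7.2]{Iw}, the discrete and continuous spectrum up to height $t$ has mass $O(t^2)$ at $z$ and at $w$. Cauchy--Schwarz and a dyadic summation bound the rest of the spectral expansion by $O(X^{1/2}(X/Y)^{1/2})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $Z$ satisfy $\log X\le Z\le X^{1/300}$, and put $G(y)=\int_y^\infty g$. Then
\[
N_{H/Z}(X)-N_{HZ}(X)=\sum_{\gamma\in\Gamma}W_0\Big(\frac{2\cosh d_\HH(z,\gamma w)-X}H\Big),\qquad W_0(y)=G(Zy)-G(y/Z).
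\]
The function $W_0$ is an odd $Z$-weight.

We apply Lemma \ref{param} and consider one triple $(\lambda,\tilde\lambda,h)$. Put $X_1=h_1(X-2)/4$. The corresponding sum is
\begin{equation}\label{onesum}
\sum_m\lambda(m+h)\tilde\lambda(m)\,\tilde W\Big(\frac{m_1-X_1}{X_1^{2/3}}\Big),\qquad\tilde W(y)=W_0(ry),
\end{equation}
where $r=4X_1^{2/3}/(h_1H)\asymp1$. Let $W(y)=\Omega(y/Z^3)$, where $\Omega$ is a fixed smooth real function supported in $[-1,1]$ and equal to $1$ near $0$. For large $X$ we have $W((m_1+h_1-X_1)/X_1^{2/3})=1$ in every non-zero term of \eqref{onesum}. By the last assertion of Lemma \ref{param}, the sum \eqref{onesum} equals
\[
e^{2\pi|h'|}\sum_m\lambda_W(m+h)\tilde\lambda_{\tilde W}(m),
\]
formed with $X_1$ in place of $X$.

Both $W$ and $\tilde W$ are $Z^3$-weights. Since $\tilde W$ is odd, $\widehat{\tilde W}(\xi)\ll Z^2|\xi|$, and so
\[
\int_\R|\widehat W\widehat{\tilde W}|\ll Z^2\int_\R|\xi\widehat W(\xi)|\,d\xi\ll Z^{-1}.
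\]
We now take $Z\asymp X^{2\delta}$ with
\[
\delta=\min\Big(\frac1{1000},\frac\eta{6A+1}\Big).
\]
Theorem \ref{shifted} and Lemma \ref{spectral} give
\[
N_{H/Z}(X)-\mathcal M(X)\ll X^{2/3}\big(Z^{-1/2}+X^\eps Z^{-1}+Z^{3A}X^{-\eta}\big)\ll X^{2/3-\delta}.
\]
Thus $N_Y(X)=\mathcal M(X)+O(X^{2/3-\delta})$ whenever $Y\asymp X^{2/3-2\delta}$. Since $N$ is non-decreasing,
\[
N_Y(X-Y)\le N(X)\le N_Y(X+Y).
\]
As $\mathcal M(X\pm Y)=\mathcal M(X)+O(Y)$, the theorem follows.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AC} M. Alsina and D. Chatzakos, \emph{CM-points and lattice counting on arithmetic compact Riemann surfaces}, arXiv:1808.01318.
\bibitem{Bi} A. Bir\'o, \emph{Local square mean in the hyperbolic circle problem}, arXiv preprint, 2024.
\bibitem{BH} V. Blomer and G. Harcos, \emph{Twisted $L$-functions over number fields and Hilbert's eleventh problem}, Geom. Funct. Anal. 20 (2010).
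\bibitem{BI} E. Bombieri and H. Iwaniec, \emph{On the order of $\zeta(\frac12+it)$}, Ann. Scuola Norm. Sup. Pisa 13 (1986).
\bibitem{Ch} F. Chamizo, \emph{Some applications of large sieve in Riemann surfaces}, Acta Arith. 77 (1996).
\bibitem{CM} F. Chamizo and R. J. Miatello, \emph{Sums of squares in real quadratic fields and Hilbert modular groups}, arXiv:1812.10725.
\bibitem{CCLR} D. Chatzakos, G. Cherubini, S. Lester and M. S. Risager, \emph{The hyperbolic circle problem over Heegner points}, arXiv preprint, 2025.
\bibitem{CD} D. Chatzakos and P. Dimakis, \emph{Square root cancellation in the hyperbolic lattice counting problem over cocompact groups}, arXiv:2609.33829.
\bibitem{Ei} M. Eichler, \emph{On theta functions of real algebraic number fields}, Acta Arith. 33 (1977).
\bibitem{FP} M. Fortier Bourque and B. Petri, \emph{The Klein quartic maximizes the multiplicity of the first positive eigenvalue of the Laplacian}, J. Differential Geom. 128 (2024).
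\bibitem{GR} S. W. Graham and C. J. Ringrose, \emph{Lower bounds for least quadratic non-residues}, Analytic number theory (Allerton Park, 1989), Birkh\"auser, 1990.
\bibitem{HB} D. R. Heath-Brown, \emph{Hybrid bounds for Dirichlet $L$-functions}, Invent. Math. 47 (1978).
\bibitem{Ir} A. J. Irving, \emph{The divisor function in arithmetic progressions to smooth moduli}, Int. Math. Res. Not. (2015).
\bibitem{Iw} H. Iwaniec, \emph{Spectral methods of automorphic forms}, 2nd ed., Amer. Math. Soc., 2002.
\bibitem{J1} M. Jutila, \emph{Lectures on a method in the theory of exponential sums}, Tata Institute, 1987.
\bibitem{J2} M. Jutila, \emph{Transformations of exponential sums}, Proceedings of the Amalfi Conference on Analytic Number Theory, Univ. Salerno, 1992.
\bibitem{Mu} R. Munshi, \emph{Shifted convolution sums for $GL(3)\times GL(2)$}, Duke Math. J. 162 (2013).
\bibitem{PR} Y. N. Petridis and M. S. Risager, \emph{Averaging over Heegner points in the hyperbolic circle problem}, Int. Math. Res. Not. (2018).
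\bibitem{PhR} R. Phillips and Z. Rudnick, \emph{The circle problem in the hyperbolic plane}, J. Funct. Anal. 121 (1994).
\bibitem{Se} A. Selberg, \emph{Equidistribution in discrete groups and the spectral theory of automorphic forms}, unpublished notes.
\bibitem{Ta} K. Takeuchi, \emph{Commensurability classes of arithmetic triangle groups}, J. Fac. Sci. Univ. Tokyo 24 (1977).
\bibitem{Vo} M. Voskou, \emph{Square-root cancellation in three hyperbolic counting problems via maximal estimates}, arXiv:2611.26738.
\bibitem{We1} A. Weil, \emph{On some exponential sums}, Proc. Nat. Acad. Sci. U.S.A. 34 (1948).
\bibitem{We2} A. Weil, \emph{Sur certains groupes d'op\'erateurs unitaires}, Acta Math. 111 (1964).
\end{thebibliography}

\end{document}
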